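\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\ga}{\mathfrak a}
\newcommand{\ini}{\operatorname{in}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[A Minkowski inequality for colengths]{A Minkowski inequality for
colengths and Hilbert functions of fiber cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write the colength of an ideal $I$ in a $d$-dimensional local ring as
$\binom{\rho(I)+d-1}{d}$ with $\rho(I)\geq0$ real. It is shown that
$\rho(IJ)\leq\rho(I)+\rho(J)$ in every regular local ring. For $d\geq2$ and
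proper ideals, equality holds only for powers of the maximal ideal. The sharp
form of Lech's inequality conjectured by Huneke, Smirnov and Validashti is
deduced for all Noetherian local rings, together with its counterpart for the
number of generators of an integrally closed ideal. The Hilbert functions of
fiber cones and associated graded rings over a Cohen--Macaulay ring are bounded
in every degree in terms of colengths and the multiplicity of the ring. Sharp
bounds for first Hilbert coefficients in regular rings are also obtained.
\end{abstract}

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d>0$, let $I$ be an
$\m$-primary ideal and let $K$ be an ideal containing $I$. We write $\lambda$
for length, $\mu$ for the minimal number of generators, $e(I)$ for the
multiplicity of $I$, and $e(R)=e(\m)$. Jayanthan and Verma \cite{jv} used the
algebra $F_K(I)=\bigoplus_{n\geq0}I^n/KI^n$ and the function
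$H_K(I,n)=\lambda(R/KI^n)$ to treat the fiber cone ($K=\m$) and the associated
graded ring ($K=I$) together. The aim of this paper is to determine how large
$H_K(I,n)$ and the Hilbert function of $F_K(I)$ can be, given the colengths of
$I$ and $K$. Extremal problems of this kind have been considered for numbers of
generators by Macaulay \cite{mac} and Berman \cite{b}, for Hilbert functions of
given multiplicity by Rossi--Valla--Vasconcelos \cite{rvv}, and for
multiplicities by Lech \cite{l}, Dao--Smirnov \cite{ds},
Huneke--Smirnov--Validashti \cite{hsv}, Huneke--Ma--Quy--Smirnov \cite{hmqs}
and Ma--Smirnov \cite{ms}.

The Hilbert series in \cite{jv}, and in the general theory of Rossi and Valla
\cite{rv}, are computed for ideals whose blow-up algebras have high depth. For
an arbitrary ideal a different tool is needed, namely a bound for the colength
of a product. At the level of multiplicities there is the Minkowski inequality
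$e(IJ)^{1/d}\leq e(I)^{1/d}+e(J)^{1/d}$ of Teissier \cite{t} and Rees--Sharp
\cite{rs}. Being asymptotic, it does not bound any individual value of a
Hilbert function.

Define the \emph{radius} $\rho(I)\geq0$ by
$\lambda(R/I)=\binom{\rho(I)+d-1}{d}$, so that $\rho(\m^a)=a$ when $R$ is
regular. The main result, Theorem \ref{main}, is proved in Section 4. It says
that in a regular local ring
\begin{equation}\label{eq:main}
\rho(IJ)\leq\rho(I)+\rho(J)
\end{equation}
for all $\m$-primary ideals $I$ and $J$. If $d\geq2$, equality holds exactly
when both are powers of $\m$. The case $J=\m$ is the real-variable form of
Macaulay's bound on $\mu(I)$. Applying \eqref{eq:main} to $I^n$ and $J^n$ and
letting $n\to\infty$ gives Teissier's inequality for regular rings. Theorem
\ref{general} is a version for arbitrary local rings.

C.~Lech \cite{l} proved in 1960 that $e(I)\leq d!\,e(R)\lambda(R/I)$. For
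$d\geq2$ this is never an equality. Huneke, Smirnov and Validashti \cite{hsv}
studied conjectured refinements, going back to Ananthnarayan and Validashti,
which are exact for the powers of the maximal ideal of a regular ring. Among
them is
\begin{equation}\label{eq:hsv}
e(I)^{1/d}\bigl(e(I)^{1/d}+1\bigr)\cdots\bigl(e(I)^{1/d}+d-1\bigr)
\leq d!\,e(R)\,\lambda(R/I).
\end{equation}
They obtained results in low dimension and proved
$e(\m I)\leq d!\,e(R)\lambda(R/I)$ for $d\geq4$. They also proposed a formula of
Lech type for the number of generators, which they proved in dimension three.
In Section 5 we prove \eqref{eq:hsv} for every Noetherian local ring, in the
stronger form $e(I)\leq e(R)\rho(I)^d$. We also prove, in every dimension, a
sharp formula of Lech type for the number of generators. We know of no earlier
statement of \eqref{eq:main}, and of no earlier proof of \eqref{eq:hsv} in
arbitrary dimension.

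The proof of \eqref{eq:main} has two ingredients. The first is an inequality
for binomial coefficients with real arguments, proved in Section 2. It drives an
induction in which a variable is removed from one of the two factors. The
second, in Section 3, is the observation that strongly stable ideals always
satisfy the hypothesis of this inequality. This comes from Lov\'asz's form of
the Kruskal--Katona theorem, by the argument with shifted families found in
Frankl's proof of that theorem \cite{f}. The passage to monomial ideals follows
Lech. For monomial ideals \eqref{eq:main} is a Brunn--Minkowski inequality for
complements of sets of lattice points. A continuous relative appears in
Kaveh--Khovanskii \cite{kk}, and a discrete inequality for finite sets in
Gardner--Gronchi \cite{gg}.

The last section returns to $F_K(I)$. For $R$ Cohen--Macaulay, $K$ proper,
$a=\rho(I)$ and $c=\rho(K)$, we show that
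\[
\lambda(I^n/KI^n)\leq e(R)\left[\binom{na+c+d-1}{d}-\binom{na+d-1}{d}\right]
\]
for all $n\geq0$, with no hypothesis on the depth of any blow-up algebra. For
regular rings we determine the cases of equality. We also bound the coefficient
$g_1$ of \cite{jv} and the first normal Hilbert coefficient.

\section{The radius of an ideal and an inequality for binomial coefficients}

Put $B_0=1$ and, for $d\geq1$,
\[
B_d(x)=\binom{x+d-1}{d}=\frac{x(x+1)\cdots(x+d-1)}{d!}.
\]
Then
\begin{equation}\label{eq:pascal}
B_d(x)-B_d(x-1)=B_{d-1}(x).
\end{equation}
The polynomial $B_d$ has non-negative coefficients. It is an increasing convex
bijection of $[0,\infty)$ with $B_d(1)=1$, and it is strictly convex there if
$d\geq2$.

\begin{definition}
Let $R$ be a Noetherian local ring of dimension $d>0$, or a polynomial ring in
$d>0$ variables over a field. The \emph{radius} of an ideal $I$ of finite
colength is the real number $\rho(I)\geq0$ with $\lambda(R/I)=B_d(\rho(I))$.
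\end{definition}

The radius reverses inclusions. It is $0$ for the unit ideal and at least $1$
for a proper ideal. In the rest of this section $d\geq2$, $P=B_d$ and
$p=B_{d-1}$, and primes denote derivatives.

\begin{lemma}\label{derivative}
Let $a\geq1$, $t>1$ and $c\geq0$ satisfy $p(ta)+P(c)=P(a)$. Then
\[
t\,p'(ta)+P'(c)<P'(a).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pascal}, $0\leq P(c)<P(a)-p(a)=P(a-1)$. Hence $a>1$. Put
$X_0=p(a)$. For $X\in[X_0,P(a)]$ define $s=s(X)\geq1$ and $z=z(X)\in[0,a-1]$ by
\[
p(sa)=X,\qquad P(z)=P(a)-X,
\]
and set
\[
U(X)=\frac{s\,p'(sa)}{X}=\sum_{j=0}^{d-2}\frac{s}{sa+j},\qquad
V(X)=\frac{P'(a)-P'(z)}{X}.
\]
At $X=p(ta)>X_0$ we have $s=t$ and $z=c$. So it is enough to show that
$U(X)<V(X)$ for $X>X_0$.

The function $s(X)$ is concave, since $p$ is increasing and convex. Each
$s/(sa+j)$ is non-decreasing and concave in $s$. Therefore $U$ is concave.

By Rolle's theorem $P'$ has $d-1$ negative real roots $-r_1,\dots,-r_{d-1}$.
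Hence $\varphi=P''/P'=\sum_i1/(x+r_i)$ is decreasing and convex on
$[0,\infty)$. Since $P^{-1}$ is concave, $\Phi=\varphi\circ P^{-1}$ is convex.
As $\Phi$ is the derivative of $P'\circ P^{-1}$, we have
\[
V(X)=\int_0^1\Phi\bigl(P(a)-\theta X\bigr)\,d\theta .
\]
Therefore $V$ is convex.

It remains to compare the tangent lines at $X_0$, where $s=1$ and $z=a-1$. Put
\[
\sigma=\sum_{j=0}^{d-2}\frac1{a+j}=\frac{p'(a)}{p(a)},\qquad
\tau=\sum_{j=0}^{d-2}\frac1{(a+j)^2}.
\]
Differentiating \eqref{eq:pascal} gives $U(X_0)=V(X_0)=\sigma$. Since
$s'(X_0)=1/(a\sigma X_0)$,
\[
X_0U'(X_0)=\frac1{a\sigma}\sum_{j=0}^{d-2}\frac{j}{(a+j)^2}
=\frac{\sigma-a\tau}{a\sigma}.
\]
The derivative of $XV(X)$ is $\varphi(z)$, so
$X_0V'(X_0)=\varphi(a-1)-\sigma$. Put $u=1/(a-1)$. At the point $a-1$ we have
$P'/P=\sigma+u$ and $P''/P=(\sigma+u)^2-(\tau+u^2)$. Thus
\[
X_0V'(X_0)=u-\frac{\tau+u^2}{\sigma+u}
=\frac{\sigma-(a-1)\tau}{(a-1)\sigma+1}.
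\]
Subtracting,
\[
X_0\bigl(V'(X_0)-U'(X_0)\bigr)
=\frac{\sigma^2-(\sigma-a\tau)}{a\sigma\bigl((a-1)\sigma+1\bigr)}.
\]
For $0\leq j\leq d-2$, the first $j+1$ terms of $\sigma$ show that
$\sigma\geq(j+1)/(a+j)$. Hence
\[
\sigma^2=\sum_{j=0}^{d-2}\frac{\sigma}{a+j}
>\sum_{j=0}^{d-2}\frac{j}{(a+j)^2}=\sigma-a\tau ,
\]
and $V'(X_0)>U'(X_0)$. For $X>X_0$ we conclude that
\[
U(X)\leq\sigma+U'(X_0)(X-X_0)<\sigma+V'(X_0)(X-X_0)\leq V(X).\qedhere
\]
\end{proof}

The next proposition is the form in which the lemma will be used.

\begin{proposition}\label{binomial}
Let $a\geq1$, $t\geq1$ and $c\geq0$ satisfy $p(ta)+P(c)=P(a)$. Then for every
$b>0$,
\[
p\bigl(t(a+b)\bigr)+P(c+b)\leq P(a+b),
\]
with equality if and only if $t=1$.
\end{proposition}

\begin{proof}
Let $D(b)=P(a+b)-P(c+b)-p(t(a+b))$, so that $D(0)=0$. If $t=1$, then $c=a-1$
and $D$ vanishes identically by \eqref{eq:pascal}. Let $t>1$. If $b_0\geq0$ and
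$D(b_0)=0$, then Lemma \ref{derivative}, applied to $a+b_0$, $t$ and $c+b_0$,
gives $D'(b_0)>0$. In particular $D$ is positive just to the right of $0$. At a
smallest positive zero of $D$ the derivative would be at most $0$. Hence $D$ has
no positive zero, and $D>0$ on $(0,\infty)$.
\end{proof}

\section{Products of monomial ideals}

Let $S=\mathbb Q[x_1,\dots,x_d]$ and $\n=(x_1,\dots,x_d)$. A monomial ideal $I$
is \emph{strongly stable} if $x_jw\in I$ implies $x_iw\in I$ for all monomials
$w$ and all $i<j$. For $d\geq2$ put $S_0=\mathbb Q[x_2,\dots,x_d]$ and
$I_0=I\cap S_0$. The radius of $I_0$ is taken in $S_0$, so it is defined by
$B_{d-1}$. Sorting monomials by whether $x_1$ divides them gives
\begin{equation}\label{eq:split}
\lambda(S/I)=\lambda(S_0/I_0)+\lambda\bigl(S/(I:x_1)\bigr)
\end{equation}
for every monomial ideal $I$ of finite colength. If $I$ is strongly stable, so
are $I_0$ and $I:x_1$.

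We recall Lov\'asz's form of the Kruskal--Katona theorem
\cite[Problem 13.31]{lo}, \cite{f}. \emph{If $\mathcal A$ is a family of
$\binom yd$ sets of cardinality $d$, where $y\geq d$ is real, then at least
$\binom y{d-1}$ sets of cardinality $d-1$ are contained in members of
$\mathcal A$.}

\begin{lemma}\label{stable}
Let $d\geq2$ and let $I$ be a proper strongly stable ideal of finite colength.
Then $\rho(I_0)\geq\rho(I)$.
\end{lemma}

\begin{proof}
To $w=x_1^{\alpha_1}\cdots x_d^{\alpha_d}$ attach the set
\[
T(w)=\{t_1<\cdots<t_d\},\qquad t_j=\alpha_1+\cdots+\alpha_j+j-1 .
\]
This is a bijection from the monomials to the $d$-element sets of non-negative
integers, and $0\in T(w)$ if and only if $w\in S_0$. Raising $t_j$ by one, when
the result is again a $d$-element set, multiplies $w$ by $x_j/x_{j+1}$ if $j<d$
and by $x_d$ if $j=d$. Such a step preserves membership in $I$. Consequently,
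if $w\notin I$ and $T(w^*)$ is entrywise at most $T(w)$, then $w^*\notin I$.

Put $a=\rho(I)$ and $c=\rho(I:x_1)$. We claim that $c\leq a-1$. This is clear
if $c=0$, so let $c\geq1$. The family
\[
\mathcal A=\{T(w): w\notin I,\ x_1\text{ divides }w\}
\]
has $\binom{c+d-1}{d}$ members, none of which contains $0$. Delete any element
from a member $T(w)$ and adjoin $0$. The resulting set is entrywise at most
$T(w)$, so it corresponds to a monomial of $S_0$ outside $I$. By Lov\'asz's
theorem,
\[
\lambda(S_0/I_0)\geq\binom{c+d-1}{d-1}=B_{d-1}(c+1).
\]
Now \eqref{eq:split} and \eqref{eq:pascal} give
$B_d(a)\geq B_{d-1}(c+1)+B_d(c)=B_d(c+1)$, proving the claim. Therefore
\[
\lambda(S_0/I_0)=B_d(a)-B_d(c)\geq B_d(a)-B_d(a-1)=B_{d-1}(a).\qedhere
\]
\end{proof}

\begin{proposition}\label{monomial}
Let $I$ and $J$ be monomial ideals of finite colength in $S$. Then
$\rho(IJ)\leq\rho(I)+\rho(J)$. If $d\geq2$, both ideals are proper and equality
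holds, then $I$ and $J$ are powers of $\n$.
\end{proposition}

\begin{proof}
Suppose first that $I$ and $J$ are strongly stable. We use induction on $d$
and, for fixed $d$, on $\lambda(S/I)+\lambda(S/J)$. There is nothing to prove if
$d=1$ or if one of the ideals is $S$. So let $d\geq2$, let $P=B_d$ and
$p=B_{d-1}$, and put
\[
a=\rho(I)\geq1,\quad b=\rho(J)\geq1,\quad f=\rho(I_0),\quad g=\rho(J_0).
\]
By Lemma \ref{stable}, $f\geq a$ and $g\geq b$. After interchanging $I$ and $J$
if necessary, we may assume that $t:=f/a\geq g/b\geq1$. Put $c=\rho(I:x_1)$.
Then \eqref{eq:split} reads $p(ta)+P(c)=P(a)$.

We have $(IJ)_0=I_0J_0$ and $IJ:x_1\supseteq(I:x_1)J$. Also $I:x_1$ has smaller
colength than $I$. By \eqref{eq:split}, the induction hypothesis and
Proposition \ref{binomial},
\begin{align*}
\lambda(S/IJ)&\leq\lambda(S_0/I_0J_0)+\lambda\bigl(S/(I:x_1)J\bigr)\\
&\leq p(f+g)+P(c+b)\\
&\leq p\bigl(t(a+b)\bigr)+P(c+b)\\
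&\leq P(a+b).
\end{align*}
This proves the inequality.

If equality holds, then $t=1$, so $f=a$ and $g=b$, and
$\rho(I_0J_0)=f+g$. The ideals $I_0$ and $J_0$ are then powers of
$(x_2,\dots,x_d)$. This is automatic for $d=2$ and follows by induction for
$d\geq3$. Thus $a$ is an integer and $x_d^a\in I$. Strong stability gives
$\n^a\subseteq I$. The two ideals have the same colength, so $I=\n^a$. In the
same way $J=\n^b$.

Now let $I$ and $J$ be arbitrary, and fix a monomial order with
$x_1>\cdots>x_d$. In characteristic zero the generic initial ideal of a
homogeneous ideal exists and is strongly stable
\cite[Theorems 15.18, 15.20 and 15.23]{e}. Hence there is
$\gamma\in\mathrm{GL}_d(\mathbb Q)$ such that $I^*=\ini(\gamma I)$ and
$J^*=\ini(\gamma J)$ are both strongly stable. They have the same Hilbert
functions as $I$ and $J$, and $I^*J^*\subseteq\ini(\gamma(IJ))$. Therefore
\[
\rho(IJ)\leq\rho(I^*J^*)\leq\rho(I^*)+\rho(J^*)=\rho(I)+\rho(J).
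\]
In the case of equality $I^*$ and $J^*$ are powers of $\n$. A homogeneous ideal
with the Hilbert function of $\n^a$ equals $\n^a$, so $I$ and $J$ are powers of
$\n$.
\end{proof}

\section{Products of ideals in local rings}

In this section we transfer Proposition \ref{monomial} to local rings, which
need not contain a field. The following notation will be used for the rest of
the paper. Let $(R,\m)$ be a Noetherian local ring of dimension $d>0$ and let
$Q=(q_1,\dots,q_d)$ be a parameter ideal. Put $\ell=\lambda(R/Q)$ and fix a
composition series
\[
Q=\ga_0\subset\ga_1\subset\cdots\subset\ga_\ell=R ,
\]
so that $\ga_{\ell-1}=\m$. Order the monomials of $S$ first by degree and then
lexicographically. For a monomial $w$, let $w(q)\in R$ be its value at
$q_1,\dots,q_d$. Let $R_w$ be the ideal generated by the $v(q)$ with $v\geq w$,
and let $R_w^+$ be the ideal generated by those with $v>w$. Put
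\[
R_{w,i}=\ga_i\,w(q)+R_w^+\qquad(0\leq i\leq\ell).
\]
Then $R_{w,0}=R_w^+$, $R_{w,\ell}=R_w$ and $R_v^+R_w\subseteq R_{vw}^+$. If $w$
is the smallest monomial of degree $n$, then $R_w=Q^n$. The ideals $R_{w,i}$
thus form a chain refining the $Q$-adic filtration, and each quotient
$R_{w,i}/R_{w,i-1}$ has length at most one.

For an ideal $L$ of $R$ and $1\leq i\leq\ell$, let $L^{(i)}\subseteq S$ be the
span of the monomials $w$ such that $R_{w,i}\subseteq L+R_{w,i-1}$. This
construction preserves inclusions. Write $L^\flat=L^{(\ell)}$.

\begin{lemma}\label{initial}
Let $K$ and $L$ be ideals of $R$.
\begin{enumerate}
\item[1.] Each $L^{(i)}$ is an ideal of $S$ containing $L^\flat$, and
$K^\flat L^{(i)}\subseteq(KL)^{(i)}$.
\item[2.] If $L$ has finite colength, then
$\lambda(R/L)=\sum_{i=1}^\ell\lambda(S/L^{(i)})$. In particular
$\rho(L^\flat)\leq\rho(L)$.
\item[3.] Exactly $e(Q)$ of the ideals $0^{(1)},\dots,0^{(\ell)}$ are zero.
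\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $v\in K^\flat$ and $w\in L^{(i)}$ be monomials. Since
$v(q)\in K+\m v(q)+R_v^+$, we can write $v(q)=\kappa+r'$ with $\kappa\in K$ and
$r'\in R_v^+$. For $\alpha\in\ga_i$ write $\alpha w(q)=y+r$ with $y\in L$ and
$r\in R_{w,i-1}$. Then $y\in R_w$, and so
\[
\alpha\,v(q)w(q)=\kappa y+r'y+v(q)r\in KL+R_{vw,i-1}.
\]
Hence $vw\in(KL)^{(i)}$. Note that $R^{(i)}=S$ for all $i$. Taking $K=R$ shows
that $L^{(i)}$ is an ideal. Taking $L=R$ shows that $K^\flat\subseteq K^{(i)}$.

2. As $L$ contains a power of $Q$, the ideals $L+R_{w,i}$ form a finite chain
from $R$ to $L$. The quotient $(L+R_{w,i})/(L+R_{w,i-1})$ has length $0$ if
$w\in L^{(i)}$ and length $1$ otherwise.

3. Counting the steps of the chain between $R$ and $Q^n$ gives
\[
\lambda(R/Q^n)=\sum_{i=1}^\ell\lambda\bigl(S/(0^{(i)}+\n^n)\bigr).
\]
The $i$th term is $B_d(n)$ if $0^{(i)}=0$, and is $O(n^{d-1})$ otherwise.
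Compare the coefficients of $n^d$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $(R,\m)$ be a regular local ring of dimension $d>0$, and let $I$ and $J$ be
$\m$-primary ideals. Then
\[
\rho(IJ)\leq\rho(I)+\rho(J).
\]
If $d\geq2$, equality holds if and only if $I$ and $J$ are powers of $\m$.
\end{theorem}

\begin{proof}
Take $Q=\m$, so that $\ell=1$. By Lemma \ref{initial} and Proposition
\ref{monomial},
\[
\rho(IJ)=\rho\bigl((IJ)^\flat\bigr)\leq\rho(I^\flat J^\flat)
\leq\rho(I^\flat)+\rho(J^\flat)=\rho(I)+\rho(J).
\]
Powers of $\m$ give equality, since $\rho(\m^a)=a$. Conversely, suppose that
$d\geq2$ and equality holds. Then $I^\flat=\n^a$ for an integer $a$. Thus
$R_w\subseteq I+R_w^+$ whenever $\deg w\geq a$. It follows that
$\m^a\subseteq I+\m^n$ for all $n$, and hence $\m^a\subseteq I$. Both ideals
have colength $B_d(a)$, so $I=\m^a$. The same argument applies to $J$.
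\end{proof}

The inequality characterizes regular rings, since for $I=J=\m$ it says that
$\lambda(R/\m^2)\leq d+1$. In other rings it holds with a correction factor
that does not depend on the ideals.

\begin{theorem}\label{general}
Let $(R,\m)$ be a Noetherian local ring of dimension $d>0$ and let
$I_1,\dots,I_r$ be $\m$-primary ideals. Put $s=\rho(I_1)+\cdots+\rho(I_r)$.
\begin{enumerate}
\item[1.] For every parameter ideal $Q$,
$\lambda(R/I_1\cdots I_r)\leq\lambda(R/Q)\,B_d(s)$.
\item[2.] If $R$ is Cohen--Macaulay, then
$\lambda(R/I_1\cdots I_r)\leq e(R)\,B_d(s)$.
\item[3.] $e(I_1\cdots I_r)\leq e(R)\,s^d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $L=I_1\cdots I_r$ and $M=I_1^\flat\cdots I_r^\flat$. By Lemma
\ref{initial} and Proposition \ref{monomial}, for all $n\geq1$ and all $i$,
\[
M^n+0^{(i)}\subseteq(L^n)^{(i)}\qquad\text{and}\qquad\rho(M^n)\leq ns .
\]
With $n=1$, Lemma \ref{initial}(2) gives the first assertion.

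For the other two, replace $R$ by $R[X]_{\m R[X]}$. This changes neither
lengths nor multiplicities, and it makes the residue field infinite. Let $Q$ be
a minimal reduction of $\m$, so that $e(Q)=e(R)$. If $R$ is Cohen--Macaulay,
then $\lambda(R/Q)=e(R)$, and the second assertion follows.

If $0^{(i)}\neq0$, then $\dim S/0^{(i)}<d$, and so
$\lambda(S/(M^n+0^{(i)}))=O(n^{d-1})$. By parts 2 and 3 of Lemma
\ref{initial},
\[
\lambda(R/L^n)\leq e(R)\,B_d(ns)+O(n^{d-1}).
\]
Multiply by $d!/n^d$ and let $n\to\infty$.
\end{proof}

Theorem \ref{main} gives a short proof that the volume of a filtration in a
regular ring exists as a limit, a fact known by other methods in greater
generality (see Cutkosky \cite{c}). It also shows that the volume bounds every
term of the Hilbert function from below.

\begin{corollary}\label{filtration}
Let $R$ be a regular local ring of dimension $d>0$. Let $\{I_n\}_{n\geq1}$ be
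$\m$-primary ideals with $I_nI_k\subseteq I_{n+k}$ for all $n$ and $k$. Then
$v=\lim_n d!\,\lambda(R/I_n)/n^d$ exists, and for all $n\geq1$,
\[
B_d\bigl(n\,v^{1/d}\bigr)\leq\lambda(R/I_n)\leq B_d\bigl(n\,\rho(I_1)\bigr).
\]
\end{corollary}

\begin{proof}
The sequence $\rho(I_n)$ is subadditive by Theorem \ref{main}. By Fekete's
lemma, $\rho(I_n)/n$ converges to its infimum $\beta$. Hence
$d!\,B_d(\rho(I_n))/n^d$ converges to $\beta^d$, and
$n\beta\leq\rho(I_n)\leq n\rho(I_1)$.
\end{proof}

We close the section with an ideal which is not a power of $\m$ but attains the
bounds after rounding.

\begin{example}
Let $R=k[\![x,y]\!]$ and $I=(x^3,xy,y^2)$. Then $\lambda(R/I)=4$, so
$\rho(I)=(\sqrt{33}-1)/2$ and $5<\rho(I)^2<6$. Since $B_2(2a)=2B_2(a)+a^2$,
Theorems \ref{main} and \ref{general} give $\lambda(R/I^2)\leq13$ and
$e(I)\leq5$. Both values are attained. Indeed $I^2=(x^6,x^4y,x^2y^2,xy^3,y^4)$
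has colength $13$, and $(xy,\,x^3+y^2)$ is a reduction of $I$ of colength $5$.
Lech's inequality gives only $e(I)\leq8$.
\end{example}

\section{The sharp form of Lech's inequality}

\begin{theorem}\label{lech}
Let $(R,\m)$ be a Noetherian local ring of dimension $d>0$ and let $I$ be an
$\m$-primary ideal. Put $\xi=(e(I)/e(R))^{1/d}$. Then
\[
\xi(\xi+1)\cdots(\xi+d-1)\leq d!\,\lambda(R/I).
\]
In particular \eqref{eq:hsv} holds. If $R$ is regular and $d\geq2$, equality
holds if and only if $I$ is a power of $\m$.
\end{theorem}

\begin{proof}
Theorem \ref{general}(3) gives $\xi\leq\rho(I)$, which is the stated
inequality. Since $e(I)^{1/d}+j\leq e(R)^{1/d}(\xi+j)$ for $j\geq0$, we obtain
\eqref{eq:hsv}.

Let $R$ be regular and $d\geq2$. Powers of $\m$ give equality. Conversely, if
$\xi=\rho(I)$, then
\[
2\rho(I)=e(I^2)^{1/d}\leq\rho(I^2)\leq2\rho(I),
\]
and $I$ is a power of $\m$ by Theorem \ref{main}.
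\end{proof}

Note that $I=\m$ gives equality in Theorem \ref{lech} in every local ring. As a
first consequence we recover the theorem of \cite{hsv} quoted in the
introduction.

\begin{corollary}
If $d\geq4$, then $e(\m I)<d!\,e(R)\lambda(R/I)$.
\end{corollary}

\begin{proof}
Put $a=\rho(I)\geq1$. By Theorem \ref{general}(3), $e(\m I)\leq e(R)(a+1)^d$.
Since $(a+1)^3<a(a+2)(a+3)$, we have $(a+1)^d<d!\,B_d(a)$.
\end{proof}

For $0\leq j\leq d$, let $\varepsilon_j(I)=e(I^{[j]},\m^{[d-j]})$ be the mixed
multiplicity of $j$ copies of $I$ and $d-j$ copies of $\m$. Thus
$\varepsilon_0(I)=e(R)$ and $\varepsilon_d(I)=e(I)$.

\begin{corollary}\label{mixed}
Write $X(X+1)\cdots(X+d-1)=\sum_js_jX^j$. Under the hypotheses of Theorem
\ref{lech},
\[
\sum_{j=1}^ds_j\,\varepsilon_j(I)\leq d!\,e(R)\,\lambda(R/I).
\]
\end{corollary}

\begin{proof}
The Teissier--Rees--Sharp inequality \cite[Section 17.7]{sh} states that
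$\varepsilon_j(I)^d\leq e(I)^je(R)^{d-j}$. Thus
$\varepsilon_j(I)\leq e(R)\xi^j$. As $s_j\geq0$, Theorem \ref{lech} applies.
\end{proof}

We turn to a bound for the number of generators of the kind proposed in
\cite{hsv}; see \cite{ds} for related inequalities. The proof uses the property
of integrally closed ideals known as $\m$-fullness \cite{g}, \cite{w}.

\begin{theorem}\label{generators}
Let $(R,\m)$ be a Noetherian local ring of dimension $d\geq2$ and let $I$ be an
integrally closed $\m$-primary ideal. Write
$(X+1)\cdots(X+d-1)=\sum_jt_jX^j$. Then
\[
\sum_{j=0}^{d-1}t_j\,\varepsilon_j(I)\leq(d-1)!\,e(R)\,\mu(I).
\]
Equality holds if $R$ is regular and $I$ is a power of $\m$.
\end{theorem}

\begin{proof}
Passing to $R[X]_{\m R[X]}$ preserves the hypotheses and all the invariants
\cite[Lemma 8.4.2]{sh}. So we may assume that the residue field is infinite.
Choose $x\in\m$ general, so that it lies in no minimal prime, is superficial
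for the pair $\m,I$, and satisfies $v(x)=v(\m)$ for each of the finitely many
Rees valuations $v$ of $I$.

If $xy\in\m I$, then $v(y)\geq v(I)$ for all these valuations, and so $y\in I$.
Hence $\m I:x=I$. Put $R'=R/xR$ and $L=\m IR'$. The kernel and cokernel of $x$
on $R/\m I$ have the same length. Therefore $\lambda(R'/L)=\mu(I)$.

The ring $R'$ has dimension $d-1$. By the Risler--Teissier theorem
\cite[Theorem 17.4.6]{sh}, the mixed multiplicities computed in $R'$ satisfy
$\varepsilon_j(IR')=\varepsilon_j(I)$ for $j\leq d-1$. In particular
$e(R')=e(R)$. Mixed multiplicities are multilinear with respect to products of
ideals, so
\[
\varepsilon_i(L)=\sum_{j=0}^i\binom ij\varepsilon_j(I)\qquad(i\leq d-1).
\]
Write $X(X+1)\cdots(X+d-2)=\sum_is_iX^i$. Then
$\sum_is_i(X+1)^i=\sum_jt_jX^j$, and hence
$\sum_is_i\varepsilon_i(L)=\sum_jt_j\varepsilon_j(I)$. The inequality follows
from Corollary \ref{mixed} applied to $L$.

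If $R$ is regular and $I=\m^a$, then $\varepsilon_j(I)=a^j$ and both sides
equal $(a+1)\cdots(a+d-1)$.
\end{proof}

\section{Hilbert functions and Hilbert coefficients of $F_K(I)$}

In this section we bound the Hilbert function of $F_K(I)$ from above. We then
use the lower bound of Theorem \ref{lech} to estimate Hilbert coefficients.

\begin{theorem}\label{fiber}
Let $(R,\m)$ be a Cohen--Macaulay local ring of dimension $d>0$ and let
$I\subseteq K$ be $\m$-primary ideals. Put $a=\rho(I)$ and $c=\rho(K)$. Then
for all $n\geq0$:
\begin{enumerate}
\item[1.] $H_K(I,n)\leq e(R)\,B_d(na+c)$.
\item[2.] $\lambda(I^n/KI^n)\leq e(R)\bigl[B_d(na+c)-B_d(na)\bigr]$.
\end{enumerate}
Suppose that $R$ is regular and $d\geq2$. If equality holds in either statement
for one $n\geq1$, then $I$ and $K$ are powers of $\m$, and equality holds in
both for all $n$.
\end{theorem}

\begin{proof}
1. This is a case of Theorem \ref{general}(2).

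2. We may assume that the residue field is infinite. Let $Q$ be a minimal
reduction of $\m$, so that $\ell=e(R)$. Put $L=I^n$ and $b_i=\rho(L^{(i)})$.
Since $L^{(i)}\supseteq(I^\flat)^n$, Proposition \ref{monomial} gives
$b_i\leq na$. Since $(KL)^{(i)}\supseteq K^\flat L^{(i)}$, it also gives
$\rho((KL)^{(i)})\leq b_i+c$. By Lemma \ref{initial}(2),
\[
\lambda(L/KL)=\sum_{i=1}^\ell
\Bigl[\lambda\bigl(S/(KL)^{(i)}\bigr)-\lambda\bigl(S/L^{(i)}\bigr)\Bigr]
\leq\sum_{i=1}^\ell\bigl[B_d(b_i+c)-B_d(b_i)\bigr].
\]
By convexity $B_d(b+c)-B_d(b)$ is non-decreasing in $b\geq0$, and the bound
follows.

Let $R$ be regular and $d\geq2$. Then $\ell=1$, and $B_d(b+c)-B_d(b)$ is
strictly increasing in $b$. So equality in either statement forces
$\rho(KI^n)=na+c$. By Theorem \ref{main},
\[
na+c=\rho(KI^n)\leq\rho(KI)+(n-1)a\leq na+c .
\]
Hence $\rho(KI)=a+c$, and $I$ and $K$ are powers of $\m$. For such ideals both
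statements are equalities.
\end{proof}

The choices $K=\m$ and $K=I$ give the fiber cone and the associated graded
ring. For $R$ regular and $n=1$, the first bound below is the real-variable
form of the bound of Macaulay \cite{mac} and Berman \cite{b}.

\begin{corollary}
Let $R$ be a Cohen--Macaulay local ring of dimension $d>0$, let $I$ be an
$\m$-primary ideal and put $a=\rho(I)$. For all $n\geq0$,
\[
\mu(I^n)\leq e(R)\binom{na+d-1}{d-1},\qquad
\lambda(I^n/I^{n+1})\leq e(R)\bigl[B_d(na+a)-B_d(na)\bigr].
\]
For every $\m$-primary ideal $K\supseteq I$, the multiplicity of $F_K(I)$ is at
most $e(R)\rho(K)\rho(I)^{d-1}$.
\end{corollary}

\begin{proof}
For the first two bounds take $K=\m$ and $K=I$ in Theorem \ref{fiber}(2), and
use \eqref{eq:pascal}. For the last, compare the coefficients of $n^{d-1}$.
\end{proof}

Following \cite{jv}, write for large $n$
\[
H_K(I,n)=e(I)\binom{n+d-1}{d}-g_1\binom{n+d-2}{d-1}+\cdots+(-1)^dg_d .
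\]
When $R$ is regular, the function $\lambda(R/\overline{I^n})$ of the integral
closures has an expansion of the same form. Its second coefficient is denoted
by $\overline e_1(I)$. Polini, Ulrich and Vasconcelos \cite{puv} proved that
$\overline e_1(I)\leq\frac{d-1}2e(I)$ in a regular local ring. Our last result
supplies the lower-order term that makes this bound sharp.

\begin{theorem}\label{coefficients}
Let $(R,\m)$ be a regular local ring of dimension $d\geq2$ and let
$I\subseteq K$ be $\m$-primary ideals. Put $e=e(I)$, and let
$e'=e(K^{[1]},I^{[d-1]})$ be the mixed multiplicity. Then
\[
\overline e_1(I)\leq\frac{d-1}2\bigl(e-e^{(d-1)/d}\bigr),\qquad
g_1\leq\frac{d-1}2\bigl(e-e^{(d-1)/d}\bigr)-e' .
\]
Both are equalities when $I$ and $K$ are powers of $\m$.
\end{theorem}

\begin{proof}
Put $\xi_n=e(KI^n)^{1/d}$. Then $\xi_n^d=en^d+de'n^{d-1}+O(n^{d-2})$, and so
$\xi_n=e^{1/d}n+O(1)$. By Theorem \ref{lech},
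\[
d!\,H_K(I,n)\geq d!\,B_d(\xi_n)
=en^d+\Bigl[de'+\binom d2e^{(d-1)/d}\Bigr]n^{d-1}+O(n^{d-2}).
\]
On the other hand,
\[
d!\,H_K(I,n)=en^d+\Bigl[\binom d2e-dg_1\Bigr]n^{d-1}+O(n^{d-2}).
\]
Comparing the coefficients of $n^{d-1}$ gives the bound on $g_1$. Since
$e(\overline{I^n})=en^d$, the same computation for $\overline{I^n}$, with $e'$
replaced by $0$, gives the bound on $\overline e_1(I)$. If $I$ and $K$ are
powers of $\m$, then Theorem \ref{lech} is an equality for all the ideals to
which it was applied.
\end{proof}

\end{document}
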